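\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}
\newcommand{\del}{\partial}

\begin{document}

\title{\textbf{Superheavy Lagrangian tori are monotone}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
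We prove that every superheavy Lagrangian torus in a closed monotone symplectic manifold is monotone. Hence in $\CP^n$, and whenever quantum homology is semisimple, no non-monotone torus is heavy. Together with the recent classification of monotone tori by Adaloglou and Hauber, this shows that the heavy Lagrangian tori of $\CP^2$ are exactly Vianna's tori $T(a^2,b^2,c^2)$. The proof uses a dilation symmetry of spectral invariants.
\end{abstract}

\tableofcontents

\section{Introduction}

Vianna \cite{V1,V2} attached a monotone Lagrangian torus $T(a^2,b^2,c^2)\subset\CP^2$ to every solution in positive integers of
\begin{equation}\label{Markov}
a^2+b^2+c^2=3abc,
\end{equation}
and showed that different unordered solutions give different Hamiltonian isotopy classes. Adaloglou and Hauber \cite{AH} have just announced that these are all the monotone tori of $\CP^2$.

Both results start from monotonicity, which makes the count of Maslov index 2 discs an invariant. Much less is known without it. All Lagrangian tori of $\CP^2$ are Lagrangian isotopic \cite{DGI}, but there is no list of their Hamiltonian isotopy classes, and in higher dimensions there is not even a list of the monotone ones. One would like to know at least which tori are seen by Floer theory. Could there be, somewhere in $\CP^n$, an unknown non-monotone torus that is as rigid as the Clifford torus? We show that there is none.

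Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n$ with $[\omega]=c_1(X)$ in $H^2(X;\R)$. A Lagrangian $L$ is \emph{monotone} if $\omega(\beta)=\mu(\beta)/2$ for all $\beta\in H_2(X,L;\Z)$, where $\mu$ is the Maslov class. Rigidity will be measured as in Entov and Polterovich \cite{EP3}. Given a field $\F$, a non-zero idempotent $e$ of the quantum homology of $X$ over $\F$ defines a functional $\zeta_e$ on $C^\infty(X)$, and with it the classes of \emph{heavy} and \emph{superheavy} subsets (see section \ref{spectral}). Superheavy sets are heavy, and heavy sets are non-displaceable.

Our main result is the following.

\begin{theorem}\label{main}
Let $L\subset X$ be a Lagrangian torus or, more generally, a closed connected Lagrangian that admits a Riemannian metric of non-negative Ricci curvature. If $L$ is superheavy for some non-zero idempotent, over some field, then $L$ is monotone.
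\end{theorem}

Nothing is assumed about the position of $L$, its holomorphic discs, or the structure of quantum homology. When the last is simple enough, weaker forms of rigidity suffice.

\begin{corollary}\label{cor}
Let $L$ be as in the first sentence of Theorem \ref{main}. Each of the following conditions forces $L$ to be monotone.
\begin{itemize}
\item[(a)] $X=\CP^n$, and $L$ is heavy for the unit over some field.
\item[(b)] $QH_{2n}(X;\F)$ is semisimple, and $L$ is heavy for some non-zero idempotent over $\F$.
\item[(c)] $L$ is a fibre of a map $X\to\R^k$ with Poisson commuting components, all of whose other fibres are displaceable.
\item[(d)] $QH_{2n}(X;\C)$ is semisimple, $L$ is spin, and $L$ has non-zero Floer cohomology for some weak bounding cochain, in the sense of \cite{FOOO2} and without bulk deformation.
\end{itemize}
\end{corollary}

In the projective plane this allows us to replace the hypothesis of monotonicity in the classification by a Floer-theoretic one.

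\begin{theorem}\label{plane}
For a Lagrangian torus $L\subset\CP^2$ the following are equivalent:
\begin{itemize}
\item[(i)] $L$ is superheavy for the unit over $\C$;
\item[(ii)] $L$ is heavy for the unit over some field;
\item[(iii)] $L$ is Hamiltonian isotopic to $T(a^2,b^2,c^2)$ for a solution of \eqref{Markov}.
\end{itemize}
\end{theorem}

Behind Theorem \ref{main} is a statement about all heavy tori. Let $T^n\times\Omega\subset X$ be an action-angle chart, with $\Omega\subset\R^n$ open and connected. There is a point $p_0\in\R^n$, not necessarily in $\Omega$, such that the fibre $L_p$ over $p$ satisfies
\begin{equation}\label{centre}
\omega(\beta)-\tfrac12\mu(\beta)=\langle p-p_0,\del\beta\rangle
\qquad\text{for all }\beta\in H_2(X,L_p;\Z).
\end{equation}

\begin{theorem}\label{rays}
Let $e$ be any non-zero idempotent. If $L_p$ is heavy for $e$, then so is every fibre over the connected component of $p$ in $\Omega\cap\{p_0+t(p-p_0):t>0\}$.
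\end{theorem}

So a single non-monotone heavy torus always comes with a continuum of pairwise disjoint ones. A last application concerns the use of tori to generate Fukaya categories. The summand of the Fukaya category of a quadric at the eigenvalue $0$ contains a Lagrangian sphere. In odd dimensions no torus reaches that summand.

\begin{corollary}\label{quadric}
Let $Q\subset\CP^{n+1}$ be a smooth quadric, with $n\ge3$ odd. Every Lagrangian torus in $Q$ with non-zero Floer cohomology, as in Corollary \ref{cor}(d), is monotone, and $0$ is not a critical value of its disc potential.
\end{corollary}

The method is to deform $\omega$, within its cohomology class, to a form $\omega_s$ that equals $(1+s)\omega$ near $L$. We find Hamiltonians for $\omega$ and $\omega_s$ with the same vector field, hence with the same Floer complex. In a fixed degree, the two action filtrations differ by the factor $1+s$ up to a bounded error. It follows that $L$ remains heavy for $\omega_s$. Moser's argument turns $(X,\omega_s)$ back into $(X,\omega)$, and it moves $L$ off itself unless $L$ is monotone.

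\begin{remark}
The closest earlier result is the theorem of Entov and Polterovich that the special fibre of a Hamiltonian torus action on $X$ is superheavy \cite[Section 1.4]{EP3}. It implies Theorem \ref{main} for toric fibres, and it too is proved by comparing action with index, but it needs an action on all of $X$. Comparisons of action and index also appear in \cite{Is,BSV,Sun}. Keeping the holomorphic curves fixed while changing their areas is Fukaya's trick \cite{Fu}; a version in Hamiltonian Floer theory was used by Tonkonog and Varolgunes \cite{TV}.
\end{remark}

\begin{remark}
Superheavy cannot be replaced by heavy in Theorem \ref{main}. The cubic surface, whose quantum homology is not semisimple, contains a continuum of disjoint tori with non-zero Floer cohomology; see \cite{FOOO2} and \cite[Remark 30.11]{AFOOO}. It also matters that we use the undeformed spectral invariants. Non-monotone tori can be superheavy in $S^2\times S^2$ after a bulk deformation \cite{FOOO1,FOOO2}, and in $\CP^2$ for the arithmetic spectral invariants of \cite{Ar}.
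\end{remark}

\begin{remark}
We do not classify the tori that fail to be heavy. Nor do we prove that every monotone torus in $\CP^n$ is heavy when $n\ge3$; compare \cite{Fa}. Theorems \ref{main} and \ref{rays} use only classical Hamiltonian Floer theory. Virtual techniques enter only in Corollary \ref{cor}(d) and the first claim of Corollary \ref{quadric}. The preprint \cite{AH}, whose present version defers some analytic proofs, is used only to pass from ``monotone'' to (iii) in Theorem \ref{plane}.
\end{remark}

Here is the plan of the paper. Section \ref{defect} constructs the forms $\omega_s$ and the vector fields that are Hamiltonian for all of them. Section \ref{spectral} reviews spectral invariants and heavy sets. Section \ref{proof} compares the two filtrations and proves Theorems \ref{main} and \ref{rays}. Section \ref{apps} derives the remaining statements.

\section{The defect class and a deformation of $\omega$}\label{defect}

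Our Hamiltonian vector fields are defined by $\iota_{X_K}\omega=-dK$. On a cotangent bundle $\pi:T^*L\to L$ we write $\lambda=p\,dq$ and $\omega=d\lambda$.

Let $L\subset X$ be a closed connected Lagrangian with a metric of non-negative Ricci curvature. If $L$ is a torus, we take a flat metric. The class $[\omega]-\mu/2\in H^2(X,L;\R)$ maps to $[\omega]-c_1(X)=0$ in $H^2(X;\R)$. Hence it comes from $H^1(L;\R)$: there is a harmonic 1-form $\alpha$ on $L$ with
\begin{equation}\label{alpha}
\omega(\beta)-\tfrac12\mu(\beta)=\int_{\del\beta}\alpha
\qquad\text{for all }\beta\in H_2(X,L;\Z).
\end{equation}
We call $\alpha$ a \emph{defect form}. If $\alpha=0$, then $L$ is monotone. \emph{Until the end of section \ref{proof} we fix a defect form and assume $\alpha\ne0$.}

By Bochner's theorem $\alpha$ is parallel. So its dual vector field $\xi$ is a nowhere vanishing Killing field that preserves $\alpha$, and $\kappa=\alpha(\xi)$ is a constant.

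Choose a Weinstein neighbourhood $V=\{|p|<4r\}$ of $L$, and put
\[
U=\{|p|<r\},\qquad V'=\{|p|\le 2r\},\qquad \Sigma=\{2r\le|p|\le3r\}.
\]
Let $\chi:X\to[0,1]$ be a smooth function that depends only on $|p|$ in $V$, equals $1$ on $V'$, and vanishes outside $\{|p|<3r\}$. Define
\begin{equation}\label{forms}
\theta=\chi\cdot(\lambda+\pi^*\alpha),\qquad
\rho=\omega-d\theta,\qquad
\omega_s=\omega+s\,d\theta=(1+s)\omega-s\rho .
\end{equation}
Thus $\omega_s=(1+s)\omega$ on $V'$, and $\omega_s=\omega$ outside $V'\cup\Sigma$.

\begin{lemma}\label{rho}
The closed form $\rho$ vanishes on $V'$. It represents $c_1(X)$ in $H^2(X;\R)$, and $\mu/2$ in $H^2(X,V';\R)\cong H^2(X,L;\R)$.
\end{lemma}

\begin{proof}
On $V'$ we have $d\theta=\omega$. The form $\rho$ is cohomologous to $\omega$. Since $\theta|_L=\alpha$, a chain $\beta$ with boundary on $L$ has $\int_\beta\rho=\omega(\beta)-\int_{\del\beta}\alpha$, which is $\mu(\beta)/2$ by \eqref{alpha}.
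\end{proof}

Fix an $\omega$-compatible almost complex structure $J_0$. Taming is an open condition. So there are a $C^0$-neighbourhood $\J$ of $J_0$ and a number $0<s_0<1/2$ such that $\omega_s$ tames every member of $\J$ for $|s|\le s_0$. In particular these $\omega_s$ are symplectic, with $[\omega_s]=c_1(X)$. We also require $s_0|\alpha|<r$. Let $L_s\subset V$ be the graph of $s\alpha$. Since $\alpha$ has no zeros,
\begin{equation}\label{disjoint}
L_s\cap L=\emptyset\qquad\text{for }s\ne0.
\end{equation}

\begin{lemma}\label{moser}
For $|s|\le s_0$ there is a diffeomorphism $\psi_s$ of $X$, isotopic to the identity, with $\psi_s^*\omega_s=\omega$ and $\psi_s(L_s)=L$.
\end{lemma}

\begin{proof}
Let $\psi_t$ be generated by the vector fields $Y_t$ with $\iota_{Y_t}\omega_t=-\theta$. Then $\psi_t^*\omega_t=\omega$. On $V'$ the field $Y_t$ is vertical and equals $-(p+\alpha)/(1+t)$. Its trajectories are therefore
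\[
t\longmapsto\Bigl(q,\ \frac{p-t\alpha_q}{1+t}\Bigr)
\]
for as long as they stay in $V'$. If $p=s\alpha_q$ and $t$ lies between $0$ and $s$, the second component has norm at most $2s_0|\alpha|<2r$. It vanishes at $t=s$.
\end{proof}

For example, let $X=S^2$ have area $2$ and let $L$ bound a disc of area $a\neq1$. Then $\int_L\alpha=a-1$, and $L_s$ bounds a disc of area $1+(1+s)(a-1)$. Thus $L\mapsto L_s$ is a dilation centred at the equator.

To do Floer theory we need Hamiltonians without degenerate orbits, so they cannot be constant on $\Sigma$. But $\Sigma$ is exactly where $\omega_s$ is not proportional to $\omega$. The field $\xi$ resolves this difficulty. Fix a compact neighbourhood $\Sigma'$ of $\Sigma$ in $V\setminus\overline U$, and a smooth function $F:X\to\R$ with
\[
F=0\ \text{ on }U,\qquad F=\langle p,\xi\rangle\ \text{ on }\Sigma'.
\]
On $\Sigma'$ the field $X_F$ is the cotangent lift of $\xi$, so it has no zeros there.

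\begin{lemma}\label{common}
Let $K:S^1\times X\to\R$ be a Hamiltonian that equals $\varepsilon F$ on $\Sigma'$, and put
\[
R=(1-\chi)K-\varepsilon\kappa\chi,\qquad K^s=(1+s)K-sR .
\]
Then the Hamiltonian vector field of $K^s$ for $\omega_s$ is the Hamiltonian vector field $X_K$ of $K$ for $\omega$.
\end{lemma}

\begin{proof}
Since $K^s=K+s\chi(K+\varepsilon\kappa)$, it is enough to check that
\[
\iota_{X_K}d\theta=-d\bigl(\chi(K+\varepsilon\kappa)\bigr).
\]
On $V'$ both sides equal $-dK$, and outside $V'\cup\Sigma$ both vanish. On $\Sigma'$ the field $X_K$ is the cotangent lift of $\varepsilon\xi$. It preserves $\lambda$, $\pi^*\alpha$ and $|p|$, hence also $\theta$. By Cartan's formula, $\iota_{X_K}d\theta=-d(\theta(X_K))$. Finally $\theta(X_K)=\chi\cdot(\varepsilon F+\varepsilon\kappa)$ there.
\end{proof}

\section{Spectral invariants}\label{spectral}

The material of this section is standard; see \cite[Chapter 12]{MS} and \cite{EP1,EP3}. It applies to each of the monotone forms $\omega_s$.

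\subsection{The Floer complex}

Let $\Lambda=\F[\mathsf q,\mathsf q^{-1}]$ with $\deg\mathsf q=2$, and let $QH_*(X;\F)=H_*(X;\F)\otimes\Lambda$. Under the quantum product, $QH_{2n}(X;\F)$ is a finite-dimensional commutative $\F$-algebra with unit $[X]$. All our idempotents lie in this algebra.

Let $x$ be a contractible 1-periodic orbit of a Hamiltonian $K$, and let $w$ be a disc bounding $x$. We write $\Delta(x,w)$ for the mean index and, if $x$ is non-degenerate, $\CZ(x,w)$ for the Conley--Zehnder index. The sign is chosen so that a minimum of a $C^2$-small function has $\CZ=n$. The mean index depends continuously on the linearised flow and is homogeneous under iteration. Moreover \cite{SZ},
\begin{equation}\label{mean}
|\Delta(x,w)-\CZ(x,w)|\le n,\qquad \Delta(x,w\#A)=\Delta(x,w)+2c_1(A).
\end{equation}

For non-degenerate $K$, the complex $CF_*(K)$ is spanned over $\F$ by the symbols $z=\mathsf q^j(x,w)$, with the identification $(x,w\#A)=\mathsf q^{-c_1(A)}(x,w)$. Their degree and action are
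\begin{equation}\label{degact}
\deg z=n-\CZ(x,w)+2j,\qquad
\A_K(z)=\int_0^1K(t,x(t))\,dt-\int_w\omega+j .
\end{equation}
Each $CF_m(K)$ is finite-dimensional. The differential counts solutions of
\begin{equation}\label{floer}
\del_\sigma u+J_t\bigl(\del_tu-X_K\bigr)=0 .
\end{equation}
The Piunikhin--Salamon--Schwarz (PSS) map identifies $QH_*(X;\F)$ with the homology of this complex. It counts Morse trajectories attached to planes that solve \eqref{floer} with $X_K$ multiplied by a cut-off function of $\sigma$.

For $0\ne e\in QH_{2n}(X;\F)$, the \emph{spectral invariant} $c(e,K)$ is the minimum, over all cycles representing $e$, of the largest action of a generator occurring in the cycle. It is $1$-Lipschitz in $K$ for the uniform norm, and so extends to all Hamiltonians. It is natural under symplectomorphisms, and $c(e+e',K)\le\max\{c(e,K),c(e',K)\}$.

\subsection{Almost complex structures: compatible and tame}

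The invariant $c(e,K)$ may be computed with a generic $J_t$ that is merely tame, and compatible near the 1-periodic orbits. Indeed, along a solution of \eqref{floer} the action drops by
\[
\iint\omega(\del_\sigma u,J_t\del_\sigma u)\,d\sigma\,dt ,
\]
and this controls the $L^2$-norm of $\del_\sigma u$ for any tame $J_t$. Compactness and the filtration are thus as usual. Continuation maps that change only $J_t$ preserve the filtration and commute with the PSS maps on homology.

\begin{lemma}\label{same}
Let $K$ be as in Lemma \ref{common}. Suppose that its 1-periodic orbits are non-degenerate and avoid $\Sigma'$. For $|s|\le s_0$, the Floer complexes of $(\omega,K)$ and $(\omega_s,K^s)$ can be taken to be the same graded complex, with the same PSS map. Only the actions of the generators differ.
\end{lemma}

\begin{proof}
Take generic $\omega$-compatible almost complex structures in $\J$. They are tamed by $\omega_s$, and they are $\omega_s$-compatible outside $\Sigma$. By Lemma \ref{common} the two Hamiltonians have the same vector field. So they have the same orbits, the same Floer and PSS equations, and the same linearised operators, which we orient in the same way. Along each orbit the two forms are positive multiples of each other, and over any disc they are homotopic as symplectic structures on $TX$. So the indices agree too.
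\end{proof}

\subsection{Heavy sets}

For a non-zero idempotent $e$ and $H\in C^\infty(X)$, put
\[
\zeta_e(H)=\lim_{k\to\infty}\frac{c(e,kH)}{k}.
\]
This functional is monotone in $H$. It satisfies $\zeta_e(aH+b)=a\zeta_e(H)+b$ for all real $b$ and all $a\ge0$.

\begin{definition}[\cite{EP3}]
A non-empty compact set $Y\subset X$ is \emph{heavy} for $e$ if $\zeta_e(H)\ge\min_YH$ for all $H$. It is \emph{superheavy} for $e$ if $\zeta_e(H)\le\max_YH$ for all $H$.
\end{definition}

Superheavy sets are heavy \cite{EP3}. A superheavy set meets every set that is heavy for the same idempotent: otherwise, test on a function equal to $0$ on the first and $1$ on the second. It is also clear from the definition that a Hausdorff limit of heavy sets is heavy.

\begin{lemma}\label{bump}
Let $H_j:X\to[0,1]$ be smooth functions equal to $1$ on $Y$. Suppose that every neighbourhood of $Y$ contains the support of $H_j$ for large $j$. If $Y$ is heavy, then $\zeta_e(H_j)\ge1$ for all $j$. Conversely, if $\zeta_e(H_j)\ge1$ for infinitely many $j$, then $Y$ is heavy.
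\end{lemma}

\begin{proof}
The first claim is the definition. For the second, take $G\in C^\infty(X)$, a number $b<\min_YG$, and a number $m\le\min\{b,\min_XG\}$. For large $j$ we have $G\ge m+(b-m)H_j$. Hence $\zeta_e(G)\ge b$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Preliminary results}

For a contractible 1-periodic orbit $x$ of any Hamiltonian, set
\[
\delta(x)=\Delta(x,w)-2\int_w\rho .
\]
This is independent of $w$, by \eqref{mean} and Lemma \ref{rho}. Write $E=|p|^2/2$ on $V$. We call a function $H$ on $X$ \emph{radial} if it is supported in $U$ and equals $g(E)$ there, where $g$ is non-increasing and constant near $0$.

\begin{lemma}\label{index}
Let $H$ be radial, and let $x\subset U$ be a 1-periodic orbit of $H$ that is contractible in $X$. Then $\delta(x)\le0$. If the metric on $L$ is flat, then $\delta(x)=0$.
\end{lemma}

\begin{proof}
The quantity $\delta$ doubles when we traverse $x$ twice. So we may assume that $TL$ is orientable along $\pi\circ x$. Choose a symplectic trivialisation $\tau$ of $x^*TX$ in which the vertical subspace of $T^*L$ is a constant Lagrangian subspace $\ell$. Then $\Delta(x,w)$ is the sum of two terms. The first is the mean index $\Delta_\tau(x)$ measured in $\tau$. The second is the Maslov index of the loop of vertical subspaces, measured in the trivialisation coming from $w$. Along $L$ the vertical subbundle is transverse to $TL$, and hence homotopic to it through Lagrangian subbundles. So the second term is $2\int_w\rho$, by Lemma \ref{rho}. This shows that $\delta(x)=\Delta_\tau(x)$.

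Let $\varphi^t$ be the geodesic flow, that is, the flow of $E$. Let $a\le 0$ and $b$ be the constant values of $g'(E)$ and $g''(E)$ along $x$. The linearised flow of $H$ at $x(0)$ is
\[
d\varphi^{at}\circ S_t,\qquad S_t(v)=v+tb\,dE(v)\,X_E .
\]
The mean index $\Delta_\tau(x)$ is the growth rate, as $T\to\infty$, of the Maslov index of the path $d\varphi^{at}S_t\ell$, $0\le t\le T$, relative to $\ell$. On paths of symplectic matrices this Maslov index is additive under products, up to an error bounded in terms of $n$. The $S_t$ form a unipotent one-parameter group, so they make a bounded contribution. Thus $\Delta_\tau(x)$ is $a$ times the corresponding growth rate for the geodesic flow. By the Morse index theorem \cite{Du}, the latter is the average number of conjugate points per unit time, counted with multiplicity. This number is non-negative, and it is zero for a flat metric.
\end{proof}

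\subsection{The setup}

Fix a radial function $H$ and an integer $k\ge1$. For small $\varepsilon>0$ consider
\[
K_0=kH+\varepsilon F .
\]
Its flow is that of $kH$ on $U$ and that of $\varepsilon F$ outside $U$. When $\varepsilon$ is small, all 1-periodic orbits of $\varepsilon F$ are constant. They avoid $\Sigma'$, where $X_F\ne0$, and computing with constant discs gives $|\delta|\le1$ for them. By Lemma \ref{index}, every contractible 1-periodic orbit of $K_0$ therefore has $\delta\le1$, and $|\delta|\le1$ in the flat case.

Now let $K$ be a generic $C^2$-small time-dependent perturbation of $K_0$ that agrees with $K_0$ on $\Sigma'$. By the Arzel\`a--Ascoli theorem, each 1-periodic orbit of $K$ is $C^1$-close to one of $K_0$. In particular it avoids $\Sigma'$, so it can be made non-degenerate by such a perturbation. By continuity of the mean index, every contractible 1-periodic orbit $x$ of $K$ satisfies
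\begin{equation}\label{deltabound}
\delta(x)\le2,\qquad\text{and }|\delta(x)|\le2\text{ in the flat case.}
\end{equation}

The perturbation and $\varepsilon$ are chosen after $k$. Since $(1-\chi)H=0$, the function $R$ of Lemma \ref{common} is
\[
R=(1-\chi)(K-kH)-\varepsilon\kappa\chi .
\]
So we can make $K-kH$ and $R$ as small as we like in the uniform norm. In particular we arrange $|R|\le1$. Then $K^s$ is also as close as we like to $(1+s)kH$.

\subsection{The proof}

A superscript $s$ on $\A$, $c$ or $\zeta$ means that the object is defined using $\omega_s$. The diffeomorphism $\psi_s$ of Lemma \ref{moser} acts trivially on homology. So $\omega$ and $\omega_s$ have the same quantum homology, and
\begin{equation}\label{natural}
\zeta^s_e(G)=\zeta_e(G\circ\psi_s)\qquad\text{for all }G\in C^\infty(X).
\end{equation}

\begin{proposition}\label{dilation}
Let $e$ be a non-zero idempotent and let $H$ be radial. Then $\zeta^s_e(H)\ge\zeta_e(H)$ for $0\le s\le s_0$. If the metric on $L$ is flat, then $\zeta_e^s(H)=\zeta_e(H)$ for $|s|\le s_0$.
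\end{proposition}

\begin{proof}
Take $K$ as in the setup, and let $z=\mathsf q^j(x,w)$ be a generator of degree $2n$. We have $K^s=(1+s)K-sR$ and $\omega_s=(1+s)\omega-s\rho$. So \eqref{degact} gives
\begin{equation}\label{compare}
\A^s_{K^s}(z)-(1+s)\A_K(z)=s\Bigl(\int_w\rho-j-\int_0^1R(t,x(t))\,dt\Bigr).
\end{equation}
The degree of $z$ being $2n$, we have $\CZ(x,w)=2j-n$. By \eqref{mean}, $-2n\le\Delta(x,w)-2j\le0$. Since $2\int_w\rho=\Delta(x,w)-\delta(x)$, this yields
\[
-n-\tfrac12\delta(x)\ \le\ \int_w\rho-j\ \le\ -\tfrac12\delta(x).
\]
By \eqref{deltabound} and $|R|\le1$, the bracket in \eqref{compare} is at least $-(n+2)$. In the flat case its absolute value is at most $n+2$.

By Lemma \ref{same}, the cycles representing $e$ are the same for $(\omega,K)$ and for $(\omega_s,K^s)$. They involve only generators of degree $2n$. Hence, for $s\ge0$,
\[
c^s(e,K^s)\ge(1+s)\,c(e,K)-s(n+2).
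\]
Letting $\varepsilon$ and the perturbation tend to zero, we obtain
\[
c^s\bigl(e,(1+s)kH\bigr)\ge(1+s)\,c(e,kH)-s(n+2).
\]
The error term does not depend on $k$. Dividing by $(1+s)k$ and letting $k\to\infty$ gives $\zeta^s_e(H)\ge\zeta_e(H)$. In the flat case the same argument gives
\[
\bigl|c^s\bigl(e,(1+s)kH\bigr)-(1+s)\,c(e,kH)\bigr|\le|s|(n+2)
\]
for both signs of $s$, and so the equality.
\end{proof}

\begin{proposition}\label{push}
If $L$ is heavy for $e$, then $L_s$ is heavy for $e$ whenever $0\le s\le s_0$. If the metric on $L$ is flat, this holds whenever $|s|\le s_0$.
\end{proposition}

\begin{proof}
Choose radial functions $H_j:X\to[0,1]$, equal to $1$ on $L$, whose supports shrink to $L$. Then $\zeta_e(H_j)\ge1$, so $\zeta^s_e(H_j)\ge1$ by Proposition \ref{dilation}. By Lemma \ref{bump}, $L$ is heavy in $(X,\omega_s)$. By \eqref{natural} and Lemma \ref{moser}, $L_s=\psi_s^{-1}(L)$ is heavy in $(X,\omega)$.
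\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $L$ is superheavy for $e$ and is not monotone. Then its defect form $\alpha$ is non-zero, so the constructions above apply. As $L$ is heavy, Proposition \ref{push} shows that $L_{s_0}$ is heavy for $e$. It must therefore meet the superheavy set $L$. This contradicts \eqref{disjoint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
Give the fibres the flat metric of the chart. Moving from the fibre over $p$ to the fibre over $p'$ preserves Maslov indices and changes areas by $\langle p'-p,\del\beta\rangle$. Together with \eqref{alpha}, this explains the existence of $p_0$ in \eqref{centre}. It also shows that $(p'-p_0)\,dq$ is a defect form for $L_{p'}$.

If $p=p_0$ there is nothing to prove. Otherwise, consider the points $p'$ of $\Omega$ on the given ray for which $L_{p'}$ is heavy. They form a closed subset of the intersection of $\Omega$ with the ray, because Hausdorff limits of heavy sets are heavy. They also form an open subset: by Proposition \ref{push}, the fibre over $p'+s(p'-p_0)$ is heavy for all small $s$ of either sign.
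\end{proof}

\section{Applications}\label{apps}

\subsection{Semisimple quantum homology}

We use the following results from the literature.
\begin{itemize}
\item[(1)] If $e\cdot QH_{2n}(X;\F)$ is a field, then $\zeta_e(-H)=-\zeta_e(H)$ for all $H$. The same holds for the unit of $\CP^n$ over any field, because its quantum homology over the subring $\F[\mathsf q^{\pm(n+1)}]$ is a graded field \cite{EP1,EP2}. In both cases heavy sets are superheavy, directly from the definitions.
\item[(2)] If all fibres but one of a map $X\to\R^k$ with Poisson commuting components are displaceable, then the remaining fibre is superheavy for every non-zero idempotent \cite{EP3}.
\item[(3)] A spin Lagrangian with non-zero Floer cohomology for some weak bounding cochain is heavy for the unit \cite[Theorem 1.6]{FOOO2}. Without bulk deformation, the spectral invariants there are those of section \ref{spectral} over $\C$, with scalars extended to the universal Novikov field. The extension does not change their values \cite{UZ}.
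\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor}]
Case (a) follows from (1) and Theorem \ref{main}. Case (c) follows from (2) and Theorem \ref{main}.

In case (b), write the idempotent as $e=e_1+\dots+e_m$, where each $e_i$ spans a field factor. Then $\zeta_e\le\max_i\zeta_{e_i}$. Take functions $H_j$ as in Lemma \ref{bump} for $Y=L$. For each $j$ some index $i$ has $\zeta_{e_i}(H_j)\ge1$, and one index does so for infinitely many $j$. For this index $L$ is heavy, hence superheavy by (1). Theorem \ref{main} applies.

Case (d) reduces to case (b) by (3).
\end{proof}

\subsection{The projective plane}

\begin{proof}[Proof of Theorem \ref{plane}]
Clearly (i) implies (ii). If (ii) holds, then $L$ is monotone by Corollary \ref{cor}(a). By the main theorem of \cite{AH}, every monotone Lagrangian torus in $\CP^2$ is Hamiltonian isotopic to some $T(a^2,b^2,c^2)$. This gives (iii).

That (iii) implies (i) is known; we recall the reason. By \cite{PT}, the disc potential of $T(a^2,b^2,c^2)$ is obtained from $x+y+(xy)^{-1}$ by a sequence of mutations. Up to monomial changes of variables, these are substitutions $(x,y)\mapsto(x,y(1+x)^{\pm1})$. Each is a diffeomorphism of the positive quadrant. So the critical point $(1,1)$ of $x+y+(xy)^{-1}$ is carried to a critical point of the new potential. With the corresponding local system, the torus has non-zero Floer cohomology over $\C$. It is therefore heavy for the unit \cite{LZ,FOOO2}, and superheavy by (1). These properties are invariant under Hamiltonian isotopy.
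\end{proof}

\subsection{Odd quadrics}

\begin{proof}[Proof of Corollary \ref{quadric}]
We have $c_1(Q)=nh$, where $h$ is the hyperplane class, and $QH_{2n}(Q;\C)\cong\C[h]/(h^{n+1}-4h)$. This algebra is semisimple. So the first claim is Corollary \ref{cor}(d).

The second claim is a symmetry argument that may be familiar to experts. Let $L\subset Q$ be a monotone torus. Its potential $W$ is a function on the space $\operatorname{Hom}(H_1(L;\Z),\C^*)$ of rank one local systems. Suppose that $y$ is a critical point with $W(y)=0$. We first find a second such point $y'\ne y$. If $W\equiv0$, any other point will do. Otherwise, define a local system $\eta$ by
\[
\eta(\del\beta)=\exp\bigl(\pi i\,\mu(\beta)/n\bigr),\qquad\beta\in H_2(Q,L;\Z).
\]
This makes sense because $H_1(Q;\Z)=0$ and closed classes have Maslov index in $2n\Z$. Only classes of Maslov index 2 contribute to $W$, so $W(\eta\,\cdot)=e^{2\pi i/n}\,W(\cdot)$. Hence $\eta\ne1$, and we take $y'=\eta y$.

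Now $(L,y)$ and $(L,y')$ are non-zero objects of the summand of the Fukaya category at the eigenvalue $0$. This eigenvalue of multiplication by $c_1(Q)$ is simple. By \cite[Corollary 2.19]{Sh}, every non-zero object then split-generates the summand. In particular, the Floer cohomology of $(L,y)$ with $(L,y')$ is non-zero.

On the other hand, Oh's spectral sequence for this Floer cohomology (see \cite{BC}) starts from the cohomology of $L$ with coefficients in the local system $y^{-1}y'$. The cohomology of a torus with coefficients in a non-trivial rank one local system vanishes. This is a contradiction.
\end{proof}

\end{document}
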